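\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\def\O{{\mathcal{O}}}
\def\F{{\mathcal{F}}}
\def\G{{\mathcal{G}}}
\def\M{{\mathcal{M}}}
\def\W{{\mathcal{W}}}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\PP{{\mathbb{P}}}
\def\K{{\mathbf{K}}}
\def\ol{\overline}
\def\wt{\widetilde}
\def\pa{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\len}{length}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Iitaka's conjecture for separable fibrations of 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\tolerance = 9999

\begin{abstract}
Let $f:X\to Z$ be a fibration from a smooth projective 3-fold to a smooth projective variety over an algebraically closed field of characteristic $p>5$. We show that
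$$\kappa(X)\ge\kappa(X_\eta)+\kappa(Z)$$
as soon as the geometric generic fiber is reduced. An example shows that this is false for $p=5$.
\end{abstract}
\maketitle

\section{Introduction}

By a {\it fibration} we mean a projective morphism $f:X\to Z$ of normal varieties with $f_*\O_X=\O_Z$. It is {\it separable} if its geometric generic fiber $X_{\ol\eta}$ is reduced, or equivalently integral. If $X$ is smooth, the generic fiber $X_\eta$ is regular, and we put $\kappa(X_\eta):=\kappa(X_\eta,K_{X_\eta})$. Iitaka's conjecture then makes sense whatever the singularities of $X_{\ol\eta}$ are.

\begin{conj}[$C_{n,m}$]\label{conj}
If $f:X\to Z$ is a fibration of smooth projective varieties of dimensions $n$ and $m$ over an algebraically closed field, then
$$\kappa(X)\ge\kappa(X_\eta)+\kappa(Z).$$
\end{conj}

A proof in characteristic zero has recently been given in \cite{Ope26}. In characteristic $p>0$ the first results assumed that $X_{\ol\eta}$ is smooth. Under this hypothesis Chen and Zhang proved $C_{n,n-1}$ \cite{CZ15}, and Ejiri and Zhang proved $C_{3,m}$ for $p>5$ \cite{EZ18}, after \cite{BCZ18,Eji17}. Zhang removed the smoothness hypothesis for 3-folds with $p>5$ when $Z$ has maximal Albanese dimension \cite{Zha20}, and treated non-uniruled bases of general type in \cite{Zha19}; see also \cite{Eji19,Xu22}. On the other hand, Cascini, Ejiri, Koll\'ar and Zhang \cite{CEKZ21} found separable counterexamples over uniruled bases in every characteristic, of dimension at most $2p-1$ for odd $p$.

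We show that in the theorem of Ejiri and Zhang ``smooth'' can be replaced by ``reduced'', with no condition on the base.

\begin{thm}\label{main}
If $p>5$, then $C_{3,m}$ holds for every separable fibration.
\end{thm}

In \cite{EZ18} the bound $p>5$ comes from the tools, such as the minimal model program. In Theorem \ref{main} it cannot be lowered.

\begin{thm}\label{example}
If $p=5$, there is a separable fibration $f:X\to Z$ from a smooth projective 3-fold to a smooth projective surface with $\kappa(Z)=0$, $\kappa(X_\eta)=1$ and $\kappa(X)=-\infty$.
\end{thm}

Fibrations over curves are always separable. We make no claim about inseparable fibrations over surfaces.

The new case of Theorem \ref{main} is that of a uniruled surface $Z$ and a singular curve $X_{\ol\eta}$. We encode $X$ by a nonlinear connection on a family of smooth curves over $Z$. If the inequality fails, then $Z$ is covered by a K3 surface, and the leading term of the connection defines a foliation whose tangent sheaf becomes ample after contracting $21$ curves. We describe such foliations precisely enough to rule out the connection. The estimates for foliations use the bend and break argument of Miyaoka and Shepherd-Barron \cite{SB92} (see also \cite{Lan15}). The study of vector fields on singular K3 surfaces goes back to \cite{RS76} and was developed by Matsumoto \cite{Mat17,Mat18}.

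Section \ref{s:pre} collects results on surfaces, and Section \ref{s:fol} describes the foliations just mentioned. Section \ref{s:red} reduces Theorem \ref{main} to a K3 base, which is treated in Section \ref{s:K3}. Theorem \ref{example} is proved in Section \ref{s:five}.

\textbf{Notation and Conventions:}
The base field $k$ is algebraically closed, and we may assume it uncountable. Except in Section \ref{s:five}, its characteristic is $p>5$. A $\Q$-divisor is {\it $\Q$-effective} if it is $\Q$-linearly equivalent to an effective one. Forms and connections on a normal surface are those on its smooth locus. We write $P^{[i]}$ for the $i$-th Hasse derivative of a polynomial $P(u)$.

For the quotient $\pi:Y\to W$ of a normal variety by a $p$-closed foliation $\F$ we have $\pi^*K_W=K_Y+(p-1)K_\F$ \cite{Eke87}. We often use {\it Cartier descent}: if a $p$-closed derivation of a local ring takes a unit value, then every module with a compatible action is extended from its invariants. In codimension one this applies to a local generator of any $p$-closed foliation of rank one.

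\section{Preliminaries}\label{s:pre}

\subsection{Known cases}

\begin{thm}\label{known}
Conjecture \ref{conj} holds
\begin{itemize}
\item[(1)] if $X_{\ol\eta}$ is a smooth curve \textup{\cite[Theorem 1.2]{CZ15}};
\item[(2)] if $\dim X=3$ and $Z$ has maximal Albanese dimension \textup{\cite[Theorem 1.4]{Zha20}}.
\end{itemize}
\end{thm}

\subsection{Log del Pezzo surfaces}
Let $W$ be a projective klt surface with $-K_W$ ample.

\begin{thm}\label{van}
Let $D$ be an ample Weil divisor on $W$. Then
\begin{itemize}
\item[(1)] $H^i(W,K_W+D)=0$ for $i>0$ \textup{\cite[Theorem 1.1]{ABL22}};
\item[(2)] every map $\O_W(D)\to\Omega_W^{[1]}$ is zero \textup{\cite[Theorem 1.2]{Kaw22}}.
\end{itemize}
\end{thm}

\begin{lem}\label{index}
Let $-K_W\equiv qM$, with $M$ a Weil divisor and $q\in\Z_{>0}$. Put $\Psi(t)=\prod(1-\zeta t)$, where $\zeta\ne1$ runs over the complex roots of unity whose order divides the Cartier index of $M$ at some point. Then $q\le\deg\Psi+3$. In case of equality,
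$$\sum_{j\ge0}h^0(jM)t^j=\frac1{(1-t)^3\Psi(t)}\quad\text{and}\quad M^2=\frac1{\Psi(1)}.$$
\end{lem}
\begin{proof}
By Riemann--Roch, $\chi(jM)$ is a quadratic polynomial in $j$ plus, for each singular point, a term depending only on the local class of $jM$. So this sequence satisfies the linear recurrence given by $(1-t)^3\Psi(t)$. By Theorem \ref{van} (1) and duality it vanishes for $-q<j<0$ and equals $h^0(jM)$ for $j\ge0$. Both assertions follow.
\end{proof}

\subsection{K3 surfaces with rational double points}
An {\it RDP K3 surface} is a projective surface $Y$ with at most rational double points whose minimal resolution $Z$ is K3. Recall that on a K3 surface nef $\Q$-divisors are semi-ample, pseudo-effective ones are $\Q$-effective, and a negative definite set of curves contracts to rational double points.

The 2-form identifies vector fields on $Y$ with 1-forms. A global vector field $v$ has constant divergence, which vanishes exactly when its 1-form is closed. The divergence of $v^p$ is the $p$-th power of that of $v$. We call a singularity $xy=z^{mp}$, of type $A_{mp-1}$, a {\it $p$-point}. We use the following facts.
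\begin{itemize}
\item Each singularity is formally the quotient of a smooth germ, its {\it smooth cover}, by a linearly reductive subgroup scheme of $SL_2$ \cite[Proposition 4.2]{LS14}. It is {\it tame}, i.e.\ the order of the group is prime to $p$, unless it has type $A_{mp-1}$ or $D_{mp+2}$.
\item Away from the $p$-points, local vector fields lift to $Z$ \cite{Wah75}. The lifts are tangent to the exceptional curves. At a $p$-point, $T_Y$ has basis $\pa_z$, $x\pa_x-y\pa_y$, and a vector field lifts if and only if it vanishes at the point. The field $\pa_z$ corresponds to $dx/x$, which has residue $i$ along the $i$-th exceptional curve $E_i$.
\item $H^0(Z,T_Z)=0$ \cite{RS76}.
\end{itemize}

\begin{lem}\label{RDP}
Let $Z\to Y$ contract $r$ curves, and let $Y$ have $n_p$ $p$-points.
\begin{itemize}
\item[(1)] If $\O_Y(L)\subset T_Y$ is saturated and $\mathcal Q$ is the cokernel of $T_Y\to\O_Y(-L)$, then $2\chi(L)\ge r+n_p-20+\len\mathcal Q$.
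\item[(2)] We have $h^0(T_Y)\le n_p$, and the Cartier operator is injective on closed global 1-forms.
\item[(3)] If $Y$ has a nonzero global form $d\log g$, for instance if $\Cl(Y)$ has $p$-torsion, then $p=7$ and $Y$ has three points of type $A_6$. The corresponding vector field vanishes at none of them.
\end{itemize}
\end{lem}
\begin{proof}
(1) Let $\mu:Z\to Y$ be the resolution. As $T_Z$ surjects onto the sum of the normal bundles of the exceptional curves, $R^1\mu_*T_Z$ has length at least $r$. Also $\chi(T_Z)=-20$ and $T_Y/\mu_*T_Z$ has length $n_p$. So $\chi(T_Y)\ge r+n_p-20$. Now use $\chi(-L)=\chi(L)$.

(2) Near a $p$-point, a 1-form is $j\,dx/x$ plus a form regular on $Z$, with $j\in k$. These numbers $j$ determine a global form, and the Cartier operator replaces them by $j^{1/p}$.

(3) Here the $j$ are integers, and $\dv_Z(g)\equiv D:=\sum j\sum_i iE_i \pmod p$, summed over the $p$-points. Thus $p^2$ divides $D^2=-\sum j^2mp(mp-1)$, that is, $\sum mj^2\equiv0\pmod p$. We have $\sum(mp-1)\le21$. Since $-1$ is not a square modulo $7$ or $11$, and $-2$ is not a square modulo $7$, there must be three nonzero terms.
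\end{proof}

\subsection{Divisors of rational 1-forms}
Let $S$ be a smooth projective surface with $\kappa(S)\ge0$, function field $F$ and minimal model $\mu:S\to Z$. Let $\omega\neq0$ be a rational 1-form with coefficients in a finite purely inseparable extension of $F$. Its order along a curve is the least order of its coefficients in a local basis of $\Omega_S$. This defines a $\Q$-divisor $L=\dv\omega$.

Suppose that $\omega$ is not proportional to a form over $F$. It is then proportional to $dz_2+c\,dz_1$ with $c^q\in F\setminus F^p$ for some power $q$ of $p$, and $d(c^q)$ is a section of $\Omega_S(q(K_S-2L))$. Hence
\begin{equation}\label{sff}
\text{$\dv\omega'-q(2L-K_S)$ is $\Q$-effective for some form $\omega'\ne0$ over $F$.}
\end{equation}

\begin{lem}\label{BB}
\begin{itemize}
\item[(1)] Let $\alpha$ be an ample $\Q$-divisor with $L\cdot\alpha>6K_S\cdot\alpha$. Then $\omega$ is proportional to a form over $F$ and defines a $p$-closed foliation. For every nef $A$, a very general point lies on a rational curve $C$ with
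$$A\cdot C\le\frac{4p\,A\cdot\alpha}{((p-1)L-pK_S)\cdot\alpha}.$$
\item[(2)] If $\kappa(S)\ge1$, then $7K_S-L$ is $\Q$-effective.
\end{itemize}
\end{lem}
\begin{proof}
(1) For $\omega'$ as in \eqref{sff} we would have $\omega\wedge\omega'\ne0$, so $(L+\dv\omega')\cdot\alpha\le K_S\cdot\alpha$, which is false. The foliation $\F=\ker\omega$ has $K_\F=K_S-L$. It is $p$-closed, because $v\mapsto v\wedge v^p$ is a section of $(p+1)K_\F-K_S$. The canonical divisor of $S/\F$ pulls back to $pK_S-(p-1)L$. Apply the theorem of Miyaoka and Mori \cite[II.5.8]{Kol96} to general curves on $S/\F$ in the class corresponding to $\alpha$, and pull back.

(2) If $6K_S-L$ is not pseudo-effective, then (1) with $A=\mu^*K_Z$ gives $A\cdot C\le4p/(5p-6)<1$. So $A\cdot C=0$. This is impossible, as there are no quasi-elliptic fibrations. We are done if $\kappa(S)=2$. Otherwise let $G$ be a general elliptic fiber. If $L\cdot G<0$, then $7K_S-L$ is big. If $L\cdot G=0$, then $L$ is torsion on the generic fiber, where $\Omega_S$ is an extension of trivial bundles. Then $6K_S-L$ is $\Q$-linearly equivalent to a vertical pseudo-effective divisor, and $7K_S-L$ is $\Q$-effective.
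\end{proof}

A {\it Fano foliation} will mean a $p$-closed foliation $\O_Y(L)\subset T_Y$ on an RDP K3 surface $Y$ of Picard number one, with $L$ ample.

\begin{prop}\label{vertex}
Let $Z$ be K3. Let $\alpha$ span an extremal ray of the nef cone of $S$, with $L\cdot\alpha>13K_S\cdot\alpha$. Then $K_S\cdot\alpha=0$, and $\alpha$ is pulled back from a contraction $Z\to Y$ on which $\omega$ defines a Fano foliation.

Moreover, let $C\subset Y$ be a curve with $L-7C$ nef. Then $7C$ is the class of the tangent sheaf of the foliation, and $6C$ is the image of a fiber of type $II^*$ of an elliptic fibration on $Z$.
\end{prop}
\begin{proof}
Put $\alpha_Z=\mu_*\alpha$ and $\varkappa=K_S\cdot\alpha$. A rational curve through a very general point of $Z$ has self-intersection at least $2$. Apply Lemma \ref{BB} (1), with $A=\mu^*\alpha_Z$, to ample approximations of $\alpha$. The Hodge index theorem gives
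\begin{equation}\label{hodge}
L\cdot\alpha\le4\sqrt{\alpha_Z^2}.
\end{equation}
Write $\alpha=\mu^*\alpha_Z-\sum m_i\mathcal E_i$, where the $\mathcal E_i$ are the total exceptional divisors. Then $m_i\ge0$ and $\sum m_i=\varkappa$. So $\alpha_Z^2\le\alpha^2+\varkappa^2$, and \eqref{hodge} forces $\alpha^2>0$. The nef cone is locally polyhedral at such a class, so $\alpha^\perp$ is spanned by curves.

Let $G$ be a fiber of an elliptic fibration on $Z$, and $t$ a coordinate on the base with polar divisor $G$. We claim that $\omega\wedge dt\ne0$. On $Z$ we have $-\dv(dt)\sim2G-\sum(G'-G'_{\rm red})$, summed over all fibers $G'$. If $m$ is the largest multiplicity in $G'$, then $12(1-1/m)$ is at most the Euler number of $G'$. So $-\dv_Z(dt)$ is $\Q$-effective. The isolated zeros of $dt$ have multiplicity at most $2$, whence $\dv_S(dt)\le\mu^*\dv_Z(dt)+3K_S$. Thus $\dv_S(dt)\cdot\alpha\le3\varkappa$, which proves the claim. Consequently
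\begin{equation}\label{pencil}
K_S+\mu^*G+(\mu^*G)_{\rm red}-L\quad\text{is $\Q$-effective.}
\end{equation}

A set of curves on $Z$ which is not negative definite supports a divisor $G$ of one of the following kinds: an elliptic fiber, a curve with $G^2>0$, or a sum of two $(-2)$-curves with $G^2>0$. Let $m$ be the largest multiplicity of $G$ at a point. Then $m\le11$ in the first case, and $m\le\frac32\sqrt{G^2}$ in the others, by the genus formula.

If $\varkappa>0$, the images in $Z$ of the curves in $\alpha^\perp$ are not negative definite. For the resulting $G$ we have $G\cdot\alpha_Z\le m\varkappa$ and $(\mu^*G)_{\rm red}\cdot\alpha\le\varkappa$. In the first case \eqref{pencil} gives $L\cdot\alpha\le13\varkappa$. In the others \eqref{hodge} and the Hodge index theorem give $L\cdot\alpha\le6\varkappa$. So $\varkappa=0$, and $Y$ is obtained by contracting the curves in $\alpha^\perp$.

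Finally take $G$ supported on $C$ and the exceptional curves of $Z\to Y$. If $G^2>0$, then \eqref{hodge} gives $L\cdot\alpha\le2\sqrt2\,C\cdot\alpha$. So $G$ is a fiber, in which $C$ has some multiplicity $m'\le6$. Taking $\omega$ over $F$, we see from $\omega\wedge dt\neq0$ that $(m'+1)C-L$ is linearly equivalent to an effective divisor on $Y$. Hence $m'=6$ and $L\sim7C$.
\end{proof}

\section{Fano foliations on K3 surfaces}\label{s:fol}

Fix a Fano foliation $\F=\O_Y(L)$, with quotient $\pi:Y\to W$, and let $Z\to Y$ be the minimal resolution. Let $\G$ be the foliation on $W$ with quotient $Y^{(p)}$, and put $L_W=K_\G$. Then
$$\pi^*L_W\sim L,\qquad -K_W\equiv(p-1)L_W.$$
So $W$ is rational and $Z$ is unirational. By \cite{Shi74}, $Z$ has Picard number $22$, and $Z\to Y$ contracts $21$ curves. Lemma \ref{RDP} gives
\begin{equation}\label{count}
2n_p\ge2h^0(L)\ge1+n_p+\len\mathcal Q.
\end{equation}
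We say that $\F$ has {\it type I} if $h^0(L)=1$, and {\it type II} if $h^0(L)\ge2$. In type I we have $n_p=1$ and $\mathcal Q=0$.

\begin{lem}\label{nonclosed}
Some element of $H^0(L)$ has nonzero divergence. In particular, if $H^0(L)$ contains a nonzero closed form, then $\F$ has type II.
\end{lem}
\begin{proof}
Otherwise all forms in $H^0(L)$ are closed. Since $\F$ is $p$-closed, the Cartier operator preserves $H^0(L)$. It is injective, so $H^0(L)$ is spanned by logarithmic forms. By Lemma \ref{RDP} (3) we get $n_p=3$ and $h^0(L)=1$, contrary to \eqref{count}.
\end{proof}

\begin{prop}\label{typeII}
Let $\F$ have type II. Then $Z$ has an elliptic fibration over the $t$-line with one of the equations below, where $T=t^p$, and $\F$ is generated by $\pa_t$, which corresponds to $dx/y$. The surface $W$ is the union of $U=\operatorname{Spec}R$ and one curve $E_0$, and $L_W=eE_0$. Write $\deg$ for the order of pole along $E_0$. The possibilities are:
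$$
\begin{array}{c|c|l|l}
&p&y^2=&(\deg x,\deg y,\deg T;\,e)\\ \hline
{\rm(a)}&11&x^3+ax+T&(4,6,11;1)\\
{\rm(b)}&7&x^3+ax+T&(2e+2,3e+3,7e;e),\ 1\le e\le5,\\
&&&(7,10,21;3),\ (9,14,28;4),\\
&&&(4,7,14;2),\ (2,3,6;1)\\
{\rm(c)}&7&x^3+ax^2+Tx&(4,6,7;1),\ (3,5,7;1)\\
{\rm(d)}&7&x^3+ax^2+Tx+b^2&(3,5,7;1)
\end{array}
$$
In \textup{(a)--(c)}, $a\ne0$ and $R$ is generated by $x,y,T$. In \textup{(d)}, $R=k[\xi,x]$ with $\xi=(y+b)/x$.
\end{prop}
\begin{proof}
Step 1: By Lemma \ref{nonclosed} there are $v_0$ and $tv_0$ in $H^0(L)$ with divergences $0$ and $1$. Thus $v_0(t)=1$. Consider the moving part of $|L|$ on $Z$, and use \cite{SD74}.

Suppose $h^0(L)=3$. Then there is a third section $gv_0$ with $v_0(g)=0$. If the moving part is twice an elliptic pencil, then $g$ is a separable function on the base, so $v_0(t)=0$. Otherwise $Z$ is birational to a double plane $w^2=f_6(g,t)$ with $v_0=\pa_t$. The vanishing of the divergence gives $\pa_tf_6=0$, so $Z$ is ruled. Both are absurd. Hence $h^0(L)=2$ and $t$ defines an elliptic fibration.

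Step 2: As $Y$ has Picard number one, some exceptional curve $\Sigma$ is horizontal. Both $v_0$ and $tv_0$ vanish at its image, so they restrict to regular vector fields on $\Sigma\cong\PP^1$. Since $v_0(t)=1$, $\Sigma$ is a section. Take a minimal Weierstrass equation $y^2=x^3+A(t)x+B(t)$ with zero section $\Sigma$. The field $v_0$ is regular on the generic fiber and tangent to $\Sigma$, so $v_0(x)=2cx$ and $v_0(y)=3cy$ with $c\in k(t)$. Its divergence with respect to $dt\wedge dx/y$ is $-c$. So $c=0$ and $A,B\in k[T]$.

Now $\deg_tA\le8$ and $\deg_tB\le12$. After affine changes of $x$ and $t$, the equation is $y^2=x^3+ax+T$ with $p\in\{7,11\}$, or $y^2=x^3+ax^2+Tx+b^2$ with $p=7$. By minimality the finite fibers are not additive. For the first equation the singular fibers are $2I_p$ and, at infinity, $II$ if $p=11$ or $II^*$ if $p=7$. For the second they are $3I_7$, or $I_{14}+I_7$ if $b=0$, and $III$ at infinity.

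Step 3: The field $\pa_t$ has poles along $2(p-1)$, respectively $18$, components of finite fibers, and these must be contracted. Any further contracted horizontal curve is a section with coordinates in $k(T)$, which meets $\Sigma$ with multiplicity at most one. Its coordinates are therefore constant, so it is $(0,\pm b)$ on the second equation. For $b\ne0$ these two sections are tangent at infinity, so at most one is contracted. No whole fiber is contracted. Neither is a chain of $13$ curves together with a section meeting its middle curve, as this is not negative definite.

Since $21$ curves are contracted, exactly one component of the fiber at infinity survives, and $W\setminus E_0$ is as stated. Case (d) is the case of two contracted sections; there we take as $\Sigma$ the one meeting the contracted component at infinity. The degrees are read off from the resolution of the fiber at infinity, and $e$ from the order of $dx/y$. The entry $(2,3,6;1)$ belongs to the component of multiplicity $6$, along which $\pi$ is ramified.
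\end{proof}

We record what will be used from this list.
\begin{itemize}
\item[(P1)] Non-constant elements of $R$ have degree at least $2e$, and the normalization of $\gr R$ vanishes in degrees $1,\dots,e$. Indeed, either $\gr R$ is normal, or it is $k[x,y,T]/(y^2-x^3)$, with normalization $k[y/x,T]$ and $\deg(y/x)=e+1$.
\item[(P2)] Except in (c) we have $U\cong\mathbb A^2$ and $\Cl(W)=\Z E_0$. In (c), $U$ has one point of type $A_1$, and $\Cl(W)$ is generated by $E_0$ and a curve $C$ with the relation $2C\sim(\deg x)E_0$.
\item[(P3)] On $U$, $\G$ is generated by the derivation $\delta$ with $\delta x=y$, $\delta T=0$. It has a pole of order $e$ along $E_0$, and a zero at a smooth point of $U$ (the node of a fiber). We have $\delta^p=H\delta$, where $H$ is the coefficient of $x^{p-1}$ in $(y^2)^{(p-1)/2}$. Thus $H\in k+kT$, and $H$ is constant only in (d) with $a=0$.
\end{itemize}

In both types $\F$ contains a global field $v\ne0$ with $v^p=v$: take divergence $1$ in type I, and $t\pa_t$ in type II. So $\O_W$ is a direct summand of $\O_Y$, and $W$ is $F$-regular, hence klt. The map $\pi$ is ramified along the zero divisor $\Gamma\sim L$ of $v$. It follows that $\pi^*$ is injective on $\Cl(W)$, and on the local class groups at points of $\Gamma$. Indeed, if $\pi^*D=\dv g$, we may take $g$ to be an eigenvector of $v$, and the eigenvalue is zero because $p$ divides $\ord_\Gamma g$. By (P2) and Lemma \ref{RDP} (3), $\Cl(W)$ has no $p$-torsion.

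\begin{lem}\label{weight}
In cases \textup{(a)--(c)}, there is no monic $P\in R[u]$ of degree $d$, $3\le d<p$, such that $\wt\delta=\delta+P\pa_u$ satisfies $\wt\delta^p=H\wt\delta$.
\end{lem}
\begin{proof}
We may assume $P=u^d+\sum_{j\ge2}c_ju^{d-j}$. Some $c_j$ is non-constant, since $H$ is. Filter $R$ by giving $x,y$ the weights $2,3$, and $T$ the weight $6$ in (a), (b) and $4$ in (c). The graded ring is a domain, $\delta$ has weight $1$, and $H$ has weight at most $p-1$. Give $u$ the weight $m=\max\operatorname{wt}(c_j)/j\ge2/d$. Then $P\pa_u$ has weight $(d-1)m>1$, so the leading form $P_0$ of $P$ satisfies $(P_0\pa_u)^p=0$. This means that $1/P_0=g'$ for a rational function $g(u)$.

Let $P_0$ have $n$ distinct roots. Using partial fractions we can take $g$ of degree $d-n<p$ with $g(\infty)=0$. Then $g$ vanishes at $\infty$ to order $d-1$, so $n=1$. Thus $P_0=u^d$, contrary to the choice of $m$.
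\end{proof}

\begin{prop}\label{divisible}
Let $M$ be an ample Weil divisor on $W$ and $l\ge2$. Suppose that $L-l\pi^*M$ is linearly equivalent to an effective divisor. Then $p=7$ and one of the following holds.
\begin{itemize}
\item[(1)] $\F$ has type II and $\pi^*M$ has no connection. Either we are in \textup{(b)} with $l\le e$, or in \textup{(c)} with $l=2$ and $L\sim2\pi^*M$.
\item[(2)] $\F$ has type I, $l=2$, $L\sim2\pi^*M$ and $(W,M)\cong(\PP(3,4,5),\O(1))$. In coordinates $x,y,z$ of degrees $3,4,5$, $\G$ is generated by
$$\pa=z\pa_x+x^2\pa_y+xy\pa_z.$$
The singular points of $Y$ are $A_2$, $D_9$, $A_4$, over the points of index $3,4,5$, and $A_6$, over a zero of $\G$ in the smooth locus. On the smooth covers of $A_2$ and $A_4$, $\F$ is nonsingular and $\Gamma$ is a coordinate axis.
\end{itemize}
\end{prop}
\begin{proof}
Step 1: Let $\F$ have type II. By (P2) we are in (b) with $l\le e$, or in the second case of (c) with $L\sim2\pi^*M$. In these cases $R$ has no element of degree $e+1$. If $\epsilon$ is a local equation of $E_0$, then $\delta\epsilon/\epsilon$ has degree $e+1$, since $\delta x/x$ or $\delta y/y$ does.

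A connection on $\pi^*M$ induces one on $\pi^*E_0$. Along $\F$ it agrees with the connection given by descent, as $H^0(-L)=0$. So its connection form is $g\,dx/y$, where $g$ is regular over $U$ and $g-\delta\epsilon/\epsilon$ has a pole of order at most $e$. The $v$-invariant component of $g$ is then an element of $R$ of degree $e+1$, a contradiction.

Step 2: Let $\F$ have type I. Then $v$ does not vanish at the unique $p$-point. Choosing $x,y$ invariant and applying the Morse lemma, we write this point as $xy=z^{mp}$ with $\F$ generated by $\pa_z$. Its image in $W$ has type $A_{m-1}$, and $\G$ is generated there by $x\pa_x-y\pa_y$.

Since $\mathcal Q=0$, at any other point off $\Gamma$ there is a local vector field $v'$ with $v\wedge v'$ a unit. Such a point is smooth, for otherwise both fields would lift and be tangent to an exceptional curve. So $v$ has no zeros off $\Gamma$, $W$ is smooth under the smooth points of $Y$, and all remaining singular points lie on $\Gamma$.

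On the smooth cover of a tame point, $v$ is linearizable with exactly one zero eigenvalue, and it commutes with the group. So the point has type $A_{r_i-1}$, $\F$ is nonsingular on the cover, and $\Gamma$ is an axis; in particular $L$ generates the local class group. We have $p_a(\Gamma)=h^0(L)-1=0$. So if all singular points on $\Gamma$ are tame, adjunction gives
\begin{equation}\label{adj}
0<L^2=-2+\sum(1-1/r_i).
\end{equation}

Step 3: Let $M_0$ be an ample generator of $\Cl(W)$ modulo torsion, and $L_W\equiv\lambda M_0$, so that $\lambda\ge l$. Apply Lemma \ref{index} to $M_0$. The $p$-point contributes at most $m-1$ to $\deg\Psi$. Any other singular point contributes at most its number of exceptional curves, with equality only in type $A$. So $\deg\Psi\le m-1+22-mp$, and
$$(p-1)(\lambda+m)\le24.$$
Hence $p=7$ and $\lambda+m\le4$.

Suppose $\lambda+m=4$. Then all other singular points have type $A_{r_i-1}$. The numbers $7$, $m$, $r_i$ are pairwise coprime, and $\sum(r_i-1)=22-7m$. By \eqref{adj} there are at least three $r_i$. This is impossible for $m=2$. For $m=1$ and $\lambda=3$, the possibilities are $(2,3,13)$, $(2,5,11)$, $(3,4,11)$, $(4,5,9)$, for which \eqref{adj} gives $L^2\prod r_i=7,23,43,79$. But Lemma \ref{index} gives $L^2=7\lambda^2M_0^2=63/\prod r_i$.

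So $\lambda=l=2$, $m=1$ and $L\sim2\pi^*M$. Then every $r_i$ is odd. As $15$ exceptional curves lie over points of $\Gamma$, one of these points is not tame, and it has type $D_9$. It contributes at most $3$ to $\deg\Psi$ for $M$, and the tame points at most $6$. Since $\deg\Psi\ge9$, equality holds, and the Cartier indices of $M$ are $3,4,5$. By Lemma \ref{index}, $\bigoplus H^0(jM)$ has the Hilbert series of $k[x,y,z]$ with degrees $3,4,5$, and $M^2=1/60$.

Step 4: The lattice $A_6+D_9+A_4+A_2$ has no proper even overlattice, so $\Cl(Y)$ is torsion free and $\Cl(W)=\Z M$. There are no curves of degree $1$ or $2$, so the sections $x,y,z$ of degrees $3,4,5$ define irreducible curves. The first two pass through the point of index $5$ and have intersection number $1/5$, so they meet only there. Likewise the last two meet only at the point of index $3$. So $x,y,z$ have no common zero, and the section ring is $k[x,y,z]$.

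The foliation $\G$ is given by a derivation of degree $2$, that is, by a combination of $z\pa_x$, $x^2\pa_y$, $xy\pa_z$. If a coefficient vanished, then $\mathbb G_m$ would act nontrivially on $W/\G=Y^{(p)}$. So we can rescale all three to $1$.
\end{proof}

\section{Reduction to a K3 base}\label{s:red}

We begin the proof of Theorem \ref{main}. By Theorem \ref{known} (2) we may assume that $Z$ is a minimal surface with $\kappa(Z)\ge0$. If $\kappa(Z)=0$, an \'etale cover and the same theorem allow us to assume that $Z$ is K3. Put $F=k(Z)$.

\subsection{The connection attached to $f$}
Let $V$ be the normalization of $X^{(p)}$ in $F\cdot k(X)^p=F\otimes_{F^p}k(X)^p$. Let $g:V\to Z$ be the induced fibration and $B$ its generic fiber. A derivation $\pa$ of $F$ extends to $\wt\pa=\pa\otimes1$, and $\pa\mapsto\wt\pa$ respects brackets and $p$-th powers. The $\wt\pa$ span a foliation with quotient $X^{(p)}$. Its canonical divisor is $g^*K_Z+\Pi$, where $\Pi\ge0$ is the polar divisor of $\wt\pa_1\wedge\wt\pa_2$ for a local basis $\pa_1,\pa_2$ of $T_Z$. Therefore
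\begin{equation}\label{K}
\kappa(X)=\kappa(V,\K),\qquad \K:=K_V+(p-1)(g^*K_Z+\Pi),
\end{equation}
and $2p_a(X_\eta)=2p_a(B)+(p-1)\deg\Pi_\eta$.

The curve $B$ is the normalized Frobenius base change of $X_\eta$. If $\Pi_\eta=0$, then $X_\eta$ is smooth and Theorem \ref{known} (1) applies. This is always the case in genus at most one. Otherwise $p_a(B)<p_a(X_\eta)$, and we must show $\kappa(\K)\ge\kappa(Z)+1$. If $p_a(B)\ge2$, this follows from \eqref{K} by induction on the genus, applied to a resolution of $V$ \cite{CP09}. So we assume that $B$ is smooth of genus at most one and that $\Pi_\eta\ne0$. We call the geometric points of $\Pi_\eta$ the {\it poles}.

\subsection{Vertical valuations}
Choose a smooth birational model $S\to Z$ such that each vertical prime divisor of $V$ dominates a curve of $S$. Let $\W$ be the set of the valuations of these divisors. Add finitely many divisorial valuations, so that $\W$ has a member over every curve of $S$.

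Let $w\in\W$ lie over $E$, normalized to extend $\ord_E$, with value group $\frac1b\Z$. Take coordinates $z_1,z_2$ at a general point of $E=\{z_1=0\}$, with dual derivations $\pa_1,\pa_2$. Let $\tau=\tau(w)$ be the order of pole of $\wt\pa_1\wedge\wt\pa_2$ at $w$. Contracting with $dz_1$ and $dz_2$ shows that each $\wt\pa_i$ has a pole of order at most $\tau$, and that
\begin{equation}\label{tau}
\tau\ge w(dz_1\wedge dz_2)\ge1-1/b.
\end{equation}
The last inequality is an equality only if $p\nmid b$ and the residue field extension is separable.

Extend $w$ to $\ol F(B)$. For a rational $m$-canonical form $\phi$ on $B_{\ol F}$ put $|\phi|_w=\frac1mw(\phi/dh^m)$, where the residue of $h$ is a separating variable. Normalizing a base change decreases the relative canonical divisor by the conductor. So if $\phi$ is defined over $F$, the order of $\phi\,(dz_1dz_2)^m$ at $w$ is $m(|\phi|_w+\beta)$, where $\beta=\beta(w)\ge0$ is the order of the conductor. Let $\psi$ be a rational 2-form on $S$. The rational section $\phi\,\psi^{pm}$ of $m\K$ has divisor $\dv\phi+m(p-1)\Pi_\eta$ on $B$, and its order at $w$ is
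\begin{equation}\label{order}
m\big(|\phi|_w+\beta+(p-1)\tau+p\ord_E\psi\big).
\end{equation}

\begin{lem}
Theorem \ref{main} holds unless $B$ has genus zero and there are at most two poles.
\end{lem}
\begin{proof}
Consider forms with at most logarithmic poles, located at the poles of $\Pi_\eta$, and with $|\phi|_w\ge0$ for all extensions of all $w$. The last condition holds for products of forms $d\log h$. If $0,1,\infty$ are poles on $\PP^1$, take $d\log u$ and $d\log(u-1)$. If $B_{\ol F}$ is $y^2=\prod(x-e_i)$ with a pole at the origin, take $dx^3/y^2=\prod d\log(x-e_i)$ and
$$(e_1-e_2)\frac{dx^2}{y^2}=d\log(x-e_3)\cdot d\log\frac{x-e_1}{x-e_2}.$$
The ring of such forms over $\ol F$ is integral over the ring of those over $F$. So there are two such forms over $F$, of equal weight, whose ratio is not in $F$. By \eqref{order} they give sections of a multiple of $\K-pg^*K_Z$, so $\kappa(\K)\ge\kappa(Z)+1$.
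\end{proof}

From now on $B_{\ol F}=\PP^1$, with a coordinate $u$ for which the poles are $\infty$ alone, or $0$ and $\infty$. For a coordinate $y$ defined over $F^{\rm sep}$ write
\begin{equation}\label{theta}
\theta_\pa:=\wt\pa(y)\pa_y=\sum_{j\le d}\omega_j(\pa)u^j\,\pa_u,\qquad\omega:=\omega_d\ne0,\qquad l:=d-1\ge2.
\end{equation}
The $\omega_j$ are 1-forms with coefficients in $\ol F$. A change of $y$ affects only the terms $j=0,1,2$. If the point $\infty$ is separable over $F$, we use only coordinates $y$ with their pole there, and then $\omega_2$ is unaffected too. If it has inseparable degree $q$, then $q$ divides the order of pole of each $\theta_\pa$ there; in particular $q\mid d-2$. With one pole, we take $u$ defined over the residue field of that pole, and put $L=\dv\omega$. If the pole $\infty$ is $F$-rational, the coefficient of $u^{2d-2}$ in $[\wt\pa_1,\wt\pa_2]=0$ gives
\begin{equation}\label{int}
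\omega_{d-1}\wedge\omega_d=0.
\end{equation}

Put $\rho(w)=|du|_w$. Thus $w$ is the Gauss valuation of some $u'=(u-u_0)/c$ with $w(c)=\rho(w)$. We call $w$ {\it good} if $\tau(w)=0$. Then the map to $S$ is smooth at $w$, so $\beta=0$, and $w$ is the Gauss valuation of a coordinate $y$ over the strict henselization at $E$. For this $y$, the expansion of $\theta_{\pa_i}$ in $u'$ has integral coefficients. With two poles this last statement requires that $w$ {\it separate} them, meaning that we can take $u_0=0$. In particular
\begin{equation}\label{good}
\ord_E\omega+l\rho(w)\ge0.
\end{equation}

Let $\phi=du$ if there is one pole, and $\phi=du/u$ if there are two. A power of $\phi$ is defined over $F$. Put
$$\nu(w)=|\phi|_w+\beta+(p-1)\tau,\qquad N=pK_S+\sum_E\nu_EE,$$
where $\nu_E$ is the minimum of $\nu$ on the members of $\W$ over $E$. Call $w$ {\it minimal} if it attains this minimum. By \eqref{order}, a section of $mN$ gives a section of $m\K$ which vanishes at the poles, for $m$ sufficiently divisible.

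\begin{lem}\label{local}
If there are two poles, then $\nu(w)\ge0$, with equality only if $w$ is good and separates them.

If there is one pole, then $\gamma:=\ord_E\omega+l\nu(w)\ge0$. If moreover $w$ is not good, then $\gamma\ge7$, with equality only if $l=2$.
\end{lem}
\begin{proof}
The first assertion is clear, and the second is \eqref{good} when $w$ is good.

Let $0<\tau<1$. By \eqref{tau}, $\tau=1-1/b$, and $w$ becomes good after adjoining $z_1^{1/b}$. So $\beta=\tau$ and $\ord_E\omega+l\rho\ge-\tau$, whence $\gamma\ge(lp-1)(1-1/b)$. This exceeds $7$ unless $l=b=2$. In that case the pole is rational and $\ord_E\omega+2\rho$ is an integer, hence nonnegative, and $\gamma\ge p$.

Let $\tau\ge1$. It is enough to show that $\ord_E\omega+l\rho\ge-\tau-1-2\beta$, as then $\gamma\ge11\tau-1$. Henselize $F$ at $E$. Take a finite normal extension $F'$ over which $w$ extends to the Gauss valuation $w'$ of $u'$, and which contains an element $c$ of order $\beta$. Let $F_1$ be the separable subextension given by the decomposition group of $w'$. The restriction $w_1$ of $w'$ to $F_1(B)$ is \'etale over $w$, and $w'$ is its only extension. So $A=\O_{w_1}\otimes_{\O_{F_1}}\O_{F'}$ has normalization $\O_{w'}$, and $c\,\O_{w'}\subset A$.

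Hence $\zeta=c\,\pa_{u'}$ and $\zeta=cu'\pa_{u'}$ are derivations of $A$. By flat base change, each is an $\O_{F'}$-linear combination of global vector fields $\zeta_j$ on $B_{F_1}$ which preserve $\O_{w_1}$. The vertical field $[\zeta_j,\wt\pa_i]$ has a pole of order at most $\tau+1$ at $w_1$. Applying it to $cu'\in A$, we see that its coefficients in $u'$ have order at least $-\tau-1-\beta$. It agrees with $[\zeta_j,\theta_{\pa_i}]$ in degrees $\ge3$. So the same bound holds for $[\zeta,\theta_{\pa_i}]$ in these degrees. Take $\zeta=cu'\pa_{u'}$ if $p\nmid l$, and $\zeta=c\,\pa_{u'}$ otherwise. The leading coefficient gives the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: the case $\kappa(Z)\ge1$]
By Lemmas \ref{local} and \ref{BB} (2), $N-K_S$ is $\Q$-effective. So $K_X-\varepsilon f^*K_Z$ is $\Q$-effective for some $\varepsilon>0$. If $\kappa(Z)=2$, it follows that $K_X$ is big.

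If $\kappa(Z)=1$, let $Z\to C$ be the elliptic fibration and $X'$ the generic fiber of $X\to C$. Then $\kappa(X)=\kappa(X')+1$. The regular surface $X'$ maps onto a smooth curve of genus one, and $K_{X'}$ is positive on the fibers. Run the minimal model program for $X'$ \cite{Tan18}. Its extremal curves are geometrically rational, hence vertical. So it ends with a minimal model whose canonical divisor is still positive on the fibers. Abundance \cite{Tan20} gives $\kappa(X')\ge1$.
\end{proof}

\section{The case of a K3 base}\label{s:K3}

Now $Z$ is K3 and we must show $\kappa(\K)\ge1$. We may assume $\kappa(N)\le0$. In both cases below we find an effective $D\sim_\Q N$ whose support is contracted by a birational morphism $S\to Z\to Y_0$ onto an RDP K3 surface, and which contains all contracted curves. Let $\W_0$ be the set of minimal valuations over curves of $Y_0$. The section of $m\K$ given by $D$ vanishes at the poles and at all vertical divisors outside $\W_0$. So it is enough to prove:
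\begin{itemize}
\item[$(*)$] Some non-constant function $h$ on $B_{\ol F}$, regular away from the poles, satisfies $w(h)\ge0$ for all extensions of all $w\in\W_0$.
\end{itemize}
Indeed, a coefficient of the minimal polynomial of $h$ is then a non-constant function on $V$ with poles only where the section vanishes.

The members of $\W_0$ will be good. To prove $(*)$ we may then replace $Y_0$ by a cover of degree prime to $p$, \'etale in codimension one. Such a cover is an RDP K3 or abelian surface.

\subsection{Descent}

\begin{lem}\label{descent}
Suppose that the poles are purely inseparable over $F$, and that $\omega$ defines a Fano foliation on a model $Y$ of $F$. Over each curve $E\subset Y$ let $w_E$ be a good valuation, separating the poles if there are two. Put $M=-\sum\rho(w_E)E$. Assume that $M$ is ample, or that $p^nM\sim0$ for some $n$.

Then the pole $\infty$ is $F$-rational. Taking $u$ over $F$, we have $\omega_j(v)=0$ for $j\ge2$, and $M\sim\pi^*M_W$ for a Weil divisor $M_W$ on $W$.
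\end{lem}
\begin{proof}
Let $j$ be the degree of $\theta_v$. If $j\ge3$, or if $j=2$ and the pole is rational, the leading coefficient shows that $-L-(j-1)M$ is $\Q$-effective. This is false. So if the pole is rational, $\wt v$ is tangent to it and acts on its normal line, which gives a connection on $M$ along $\F$. Its $p$-curvature lies in $H^0(-pL)=0$, so $M$ descends.

It remains to exclude that the closed point $Q\in B$ under $\infty$ has degree $q>1$. By the above, $\wt v$ is regular at $Q$. For a function $y\in\O_{B,Q}$ with $dy\ne0$ at $Q$, put
$$a=y(Q)^q\in F\setminus F^p,\qquad c=\Big(\frac{d(1/u)}{dy}(\infty)\Big)^q,\qquad\omega'=c\,da.$$
After scaling $u$ we have $c\in F(Q)^q$. The form $\omega'$ does not depend on $y$: if $y'(Q)=\sum b_iy(Q)^i$, then $a'=\sum b_i^qa^i$, so $da'=(dy'/dy)^qda$.

Over the strict henselization at $E$, take the model $\PP^1$ given by $w_E$. Let $y$ be a relative coordinate at the point where the closure of $Q$ meets the special fiber. This shows $\ord_E\omega'\ge-q\rho(w_E)$, so $\dv\omega'\ge qM$. Hence $\omega'(v)=0$. So $v(a)=0$, $\wt v$ is tangent to $Q$, and $a,c\in k(W)$.

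Now use only $\wt v$-invariant functions $y$. Then $b_i\in k(W)$ above, so $c\,da$ is a well-defined rational form $\omega'_W$ on $W$. At the point just considered, a local generator of $\F$ has a regular lift. By Cartier descent there is an invariant relative coordinate there. So $\pi^*\dv\omega'_W\ge qM$.

By Theorem \ref{van} (2), $\dv\omega'_W$ is not ample. So $M$ is not ample and $\pi^*\dv\omega'_W=qM$. As $\Cl(W)$ has no $p$-torsion, $\dv\omega'_W$ is principal. We obtain a global 1-form $\omega''$ on $W$ with $\pi^*\omega''\ne0$. Forms pulled back by $\pi$ are closed, so $\F$ has type II by Lemma \ref{nonclosed}. Then $\omega''(\delta)$ is a nonzero element of $R$ of degree at most $e$, hence a constant. This contradicts the existence of a zero of $\delta$ in (P3).
\end{proof}

\subsection{Two poles}

\begin{proof}[Proof of Theorem \ref{main}: the case of two poles]
Step 1: By Lemma \ref{local}, $N$ is effective and contains the exceptional curves of $S\to Z$. Since $\kappa(N)=0$, its support is negative definite. So we can take $D=N$. Every $w\in\W_0$ is good and separates the poles. If the poles are conjugate, the corresponding double cover of $Y_0$ is therefore \'etale in codimension one, and we pass to it. Put
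$$M_1=-\sum_E\min w(u)\,E,\qquad M_2=\sum_E\max w(u)\,E,$$
where $w$ runs over the members of $\W_0$ over $E$. Let $L_1,l_1$ and $L_2,l_2$ be the data $\dv\omega,l$ at $\infty$ and at $0$. Then $M_1+M_2\ge0$, and $D_i:=L_i-l_iM_i\ge0$ by \eqref{good}.

If $-M_1$ or $-M_2$ is $\Q$-effective, then $(*)$ holds for some $h\in F\cdot u^{\pm n}$. This is so when $Y_0$ is abelian, as $\Omega_{Y_0}$ is then trivial. Suppose that $Y_0$ is K3 and neither divisor is pseudo-effective.

Choose an extremal nef class on $Y_0$ which is positive on $M_i$. Proposition \ref{vertex} gives a contraction $Y_0\to Y_i$ on which $L_i$ is a Fano foliation and $M_i$ is ample. By Lemma \ref{descent} both poles are rational, so we take $y=u$ in \eqref{theta}. For $w\in\W_0$ over $E=\{z_1=0\}$, the form $\omega_1-w(u)\,dz_1/z_1$ is regular along $E$. So $M_1$ and $M_2$ have connections. Hence both $Y_i$ are as in Proposition \ref{divisible} (2). In particular $l_1=l_2=2$, and $D_i$ is contracted on $Y_i$.

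Step 2: Suppose $\omega_3\wedge\omega_{-1}\ne0$. Then $-L_1-L_2$ is $\Q$-effective, so $D_1=D_2=0$ and $L_1=2M_1=-2M_2$ on $Y_0$. Consider the global 1-form on $Y_1$. It is regular on the resolution, except for simple poles along the six curves over $A_6$. But $M_1$ is Cartier at that point of $Y_1$, so $L_1=2M_1$ shows that the form has even order along those of the six curves which lie on $Y_0$. So none lies on $Y_0$. Then $L_1$, and hence $-M_2$, is $\Q$-effective, a contradiction.

Step 3: Suppose $\omega_{-1}=c\,\omega_3$, and work on $Y_1$. The function $\omega_0(v)$ is a section of $M_1-L_1$, so it vanishes. Thus $\wt v(u)\in Fu$, and we can rescale $u$ to be invariant. Then $c\in k(W)$ is a section of $4M_W$. So
$$D_2+2(M_1+M_2)=\dv c+4M_1=\pi^*\{y=0\}=:C.$$
The divisor $C$ is prime, because $\pa y\notin(y)$. So $C=D_2$ on $Y_1$. It is contracted on $Y_2$, so its self-intersection on $Y_0$ is negative. Hence some curve $E\subset Y_0$ lies over a singular point of $Y_1$ on $C$. As $\pa y=x^2$, this point has type $A_{r-1}$ with $r\in\{3,5\}$.

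Pass to the smooth cover. There $\ord_E$ is monomial, with weights $i/r$ and $(r-i)/r$. Rescale $u$ by a local equation of $M_1$. Then $\omega_3$ does not vanish at the origin, $\omega_1$ is regular, and $c$ is an equation of $C$. So $\ord_E\omega_3<0$, and $\omega_1$ has no residue along $E$. Let $\rho=w(u)\in\frac1r\Z$ for some $w\in\W_0$ over $E$. Goodness gives
$$\ord_E\omega_3+2\rho\ge0,\qquad\ord_E\omega_3+\ord_Ec-2\rho\ge0,\qquad\rho=0\text{ in }k.$$
So $\rho\ge7/r$ and $\ord_Ec>14/r$.

On the other hand $C\cdot\Gamma=7\cdot4\cdot2/60=14/15$, and both curves pass through $A_2$ and $A_4$. So $c$ vanishes to order at most $3$ on the axis $\Gamma$. Therefore $\ord_Ec\le3(r-1)/r\le12/r$, a contradiction.
\end{proof}

\subsection{One pole}
In the situation of Lemma \ref{descent}, $\wt v$ is now an affine connection without $p$-curvature, so we can choose $u$ with $\wt v(u)=0$. If $\pa$ is a local generator of $\G$, then $\wt\pa$ preserves $k(W)[u]$. The good valuations descend as well. That is, for each curve $C=\{\epsilon=0\}$ of $W$ there is a {\it center} $u_C$, in the fraction field of the strict henselization at $C$, such that $\wt\pa(u')$ has integral coefficients in $u'=\epsilon^{-\rho}(u-u_C)$.

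Suppose that $p\nmid d$ and the leading coefficient is a unit. If we translate $u$ so that the term $u^{d-1}$ disappears, then we can take $u_C=0$. We call this {\it centering}.

\begin{prop}\label{notample}
With one pole, the divisor $M$ of Lemma \ref{descent} is not ample.
\end{prop}
\begin{proof}
Otherwise Proposition \ref{divisible} applies, by \eqref{good}. In case (b), scale $u$ so that $M_W$ is supported on $E_0$. The zero divisor $L_W-lM_W$ of the leading coefficient has degree less than $e$, so it misses $U$ by (P1). After centering, $\wt\delta(u)$ is a constant times a monic element of $R[u]$ of degree $d\le6$. Scaling $u$ by a constant, we contradict Lemma \ref{weight}.

In the other cases $l=2$ and $L=2M$. After centering, all $u_C$ vanish and $\omega_1$ gives a connection on $M$. So we are in case (2). Then $\wt\pa$ is a derivation of degree $2$ of $k[x,y,z,u]$, with $\deg u=1$, so after scaling $\wt\pa(u)=u^3+cx$. Let $\mathbf e$ be the Euler field. As the foliations are $p$-closed, $\wt\pa^7=A\wt\pa+A'\mathbf e$ with $A,A'\in k[x,y,z]$.

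Along the line $x=z=0$ the field $\pa$ vanishes, with normal eigenvalues $\pm\sqrt y$. So $A'=0$ and $A\ne0$ on this line. Over it $\wt\pa=u^3\pa_u$, whose seventh power is zero. This is a contradiction.
\end{proof}

\begin{prop}\label{flat}
Suppose that there is one pole, and that $p^nM\sim0$ in Lemma \ref{descent}. Then $\F$ has type II, case \textup{(d)}. For a suitable $u$ we have $M=0$ and
$$\theta_\pa=\frac{\pa x}{y}\,P(u)\,\pa_u\qquad\text{with }P\in k[u].$$
\end{prop}
\begin{proof}
As $\Cl(W)$ has no $p$-torsion, we can choose $u$ invariant with $M=0$. Then $\omega$ is a global form on $Y$, pulled back from a rational form on $W$, hence closed. So $\F$ has type II. Put $P=\wt\delta(u)$, so that $\wt\delta^p=H\wt\delta$. Write $O(n)$ for an element with a pole of order at most $n$. Put $e_C=e$ for $C=E_0$ and $e_C=0$ otherwise. Goodness says that
\begin{equation}\label{O}
P^{[i]}(u_C)=O(e_C)\quad(i\ge1),\qquad P(u_C)-\delta u_C=O(e_C).
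\end{equation}

Let $\M$ be the space of $G\in k(W)[u]$ with $G^{[i]}(u_C)=O(e_C)$ for all $i\ge0$ and all $C$. It is closed under Hasse derivatives and contains $P^{[i]}$ for $i\ge1$. By (P1) its elements have constant leading coefficient. We scale $u$ so that $P$ is monic. It suffices to show that $P\in k[u]$ after a translation of $u$: then $H$ is constant, and (P3) puts us in case (d).

Step 1: We show that a translate of $u$ lies in $\M$. A non-constant monic element of $\M$ of least degree has the form $\Lambda(u)+I$, with $\Lambda\in k[u]$ additive and $I\in k(W)$; in this case put $\varepsilon=0$. If $\M=k$, then $P$ itself has this form; put $\varepsilon=1$. In the latter case $\wt\delta^pu=HP$ gives $H=\Lambda'(0)^{p-1}$, so $e=1$. In both cases
\begin{equation}\label{add}
\Lambda(u_C)+I-\varepsilon\,\delta u_C=O(e_C).
\end{equation}
We may assume that $q=\deg\Lambda\ge p$. By \eqref{add}, conjugates of $u_C$ differ by regular elements, so we can take $u_C\in k(W)$.

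Consider the problem of finding $g\in k(W)$ with $u_C-g$ regular for $C\ne E_0$, and $u_{E_0}-g=O(n)$. We have $H^1(W,nE_0)=0$ for $n\ge0$, by Theorem \ref{van} (1). So the only obstructions are the classes $o_{n,Q}\in H^2_Q(\O_W(nE_0))$ of the polar parts, at closed points $Q$.

For $Q\in U$, \eqref{add} gives $\Lambda(o)=\varepsilon\,\delta o$. On the smooth cover a nonzero class has pole order at least $2$. Frobenius multiplies this order by $p$, while $\delta$ raises it by at most one. So $o=0$.

For $Q\in E_0$ the class vanishes for large $n$. Let $n$ be least with this property, and suppose $n\ge2$. By \eqref{add}, the $q$-th power of $o_{n-1,Q}$ is zero, since $\max\{nq/p,\,e,\,\varepsilon(n+2)\}\le q(n-1)$. As $W$ is $F$-pure, $o_{n-1,Q}=0$, a contradiction. So $g$ exists for $n=1$, and $u-g\in\M$.

Thus we may assume that $u_C=0$ on $U$ and $P\in R[u]$, and that $u_0:=u_{E_0}$ has a pole of order $s\le e$.

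Step 2: Suppose $P\notin k[u]$. Then $s\ge1$, by \eqref{O} and (P1). Let $cu^i$ be the highest term of $P$ with $c\notin k$. So $\deg c\ge2e$, and $P^{[i]}=G+c$ with $G\in k[u]$. By \eqref{O}, $G$ has degree $n\ge1$. Its proper Hasse derivatives lie in $\M\cap k[u]$, so they have degree at most $e/s\le5$. Hence either $n$ is a power of $p$ (possibly $1$), or $(n-1)s\le e$.

The leading term of $u_0$ is separable over the graded field of $k(W)$. So by (P1), no $p^j$-th power of it lies in $\gr R$.

Suppose $i=0$, so that $n=d$. If $(d-1)s\le e$, then $d\le6$ and $e\ge2$, against Lemma \ref{weight}. So $d$ is a power of $p$. By \eqref{O}, $G(u_0)+c=O(s+e+1)$, and the preceding remark forces $ds\le s+e+1$. Then $d=7$, $s=1$, $e=5$ and $\deg c\le7<2e$, a contradiction.

So $i\ge1$, $G(u_0)+c=O(e)$, and $n$ is not a power of $p$. Thus $2e\le\deg c=ns\le e+s$, which gives $s=e$ and $n=2$. The leading term of $u_0$ is integral over $\gr R$, so by (P1) it is not rational. Hence $u_0$ has a conjugate $u_0'$ with the opposite leading term. Each root of an element of $\M$ differs from $u_0$ or from $u_0'$ by a pole of order at least $e$. So the elements of $\M$ have degree at most $2$.

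It follows that $P$ is a cubic plus an additive polynomial over $k$. If $d\ge p$, then $P(u_0')-P(u_0)-\delta(u_0'-u_0)$ has a pole of order $de$, against \eqref{O}. So $d=3$, and by Lemma \ref{weight} we are in case (d), with $e=s=1$.

Step 3: After a constant translation, $P=u^3+c_2u+c_3$. By \eqref{O},
$$c_2=-3u_0^2+O(1),\qquad 2u_0^3+\delta u_0-c_3=O(2),$$
and the same holds for $u_0'$. So $c_3=O(2)$ and $\delta u_0/u_0=-2u_0^2+O(1)$. Since $\deg x=3$ and $\delta x/x=\xi+O(1)$, we have $\delta u_0/u_0=\xi/3+O(1)$. Therefore $c_2\in\xi/2+k$ and $c_3\in k\xi+k$.

Give $\xi,x,u$ the weights $1,2,\frac12$. The leading part of $\wt\delta$ is
$$\wt\delta_0=\delta_0+(u^3+\xi u/2)\pa_u,$$
where $\delta_0$ is the derivation $\delta$ for $a=b=0$. As $H$ has weight at most $4$, we get $\wt\delta_0^7=0$. Now $\delta_0x=\xi x$, so $\wt\delta_0(x/u^2)=-2x$, and hence $\delta_0^6x=0$. But on $y^2=x^3+Tx$,
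$$\delta_0^2x=\tfrac12(3x^2+T),\qquad\delta_0^4x=\tfrac12(15x^3+9Tx),\qquad\delta_0^6x\equiv\tfrac94T^2\pmod{x\,k[x,T]}.$$
This is a contradiction.
\end{proof}

\begin{prop}\label{torsion}
Suppose that there is one pole, that $Y_0$ is an RDP K3 or abelian surface, and that all members of $\W_0$ are good. Suppose that $M=-\sum\rho(w)E$ satisfies $p^nM\sim0$ and $L=lM$ on $Y_0$. Then $(*)$ holds.
\end{prop}
\begin{proof}
Step 1: Let $p\nmid d$. The form $\vartheta=d\,\omega u+\omega_{d-1}$ has order at least $(2-d)\rho(w)=\ord_E\omega+\rho(w)$ at each $w\in\W_0$. If $\omega$ is proportional to a form over $F$, then $\omega_{d-1}$ is proportional to $\omega$. For a rational pole this is \eqref{int}. Otherwise it holds because $q$ divides the order of pole of $\theta_\pa$ for $\pa\in\ker\omega$. In this case put $h_0=\vartheta/\omega$.

In the other case take $\omega'$ from \eqref{sff}. Since $K_{Y_0}$ and $L$ are torsion, we have $\dv(\omega'\wedge\omega)=\dv\omega'+\dv\omega$. Put $h_0=(\omega'\wedge\vartheta)/(\omega'\wedge\omega)$.

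In both cases $h_0$ is linear in $u$ and $w(h_0)\ge\rho(w)$. As $M$ is torsion, $(*)$ holds for some $h\in F\cdot h_0^m$.

Step 2: Let $p\mid d$. Then the pole is rational and $p\nmid l$. We have $L\sim0$. On an abelian surface this is clear. On a K3 surface, $L\not\sim0$ would give $p$-torsion, and then $\chi(L)>0$ by Lemma \ref{RDP}, which is absurd. So $M\sim0$, and we scale $u$ so that $M=0$. Then $\omega$ is a global 1-form with isolated zeros.

Two centers over the same curve cannot differ by a pole of order $s\ge1$, since $ds>s+1$. So the centers are unique and rational modulo regular functions, and they define a $\mathbb G_a$-torsor outside a finite subset of $Y_0$. It is enough to extend this torsor to $Y_0$. Its class in the finite-dimensional space $H^1(\O_{Y_0})$ is then killed by an additive polynomial $\Lambda\neq0$, and $(*)$ holds for some $h\in\Lambda(u)+F$.

Step 3: Suppose that the torsor is nontrivial on the punctured formal neighborhood of a point. It stays nontrivial on the smooth cover $\operatorname{Spec}A'$, as the covering splits. After a cover of degree prime to $p$, we may assume that the local ring $A$ is either $A'$ or the ring of a $p$-point. The regular functions of degree at most one on the torsor over $A'$ form a reflexive, hence free, module $\mathcal E$ with trivial determinant. Choose a basis $X_i=a_iu+b_i$ of eigenvectors, so that $X_1X_2$ is defined over $A$. By nontriviality $J=(a_1,a_2)$ is primary to the maximal ideal.

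For a derivation $\pa$ of $A$, the function $\wt\pa(X_1X_2)$ lies in $S^{d+1}\mathcal E$. So its leading coefficient $2a_1a_2\omega(\pa)$ lies in $J^{d+1}$. Hence
\begin{equation}\label{mult}
\text{$\omega(\pa)$ has multiplicity at least $d-1\ge6$ on $A'$, for every $\pa$.}
\end{equation}

Let $v$ be the vector field of $\omega$. The function $\omega(v^p)$ is constant, so it vanishes by \eqref{mult}. Thus $v^p=cv$ with $c\in k$.

Suppose $c\ne0$, so that $v$ is semisimple. If $A=A'$, then $v$ has multiplicity at most one, against \eqref{mult}. At a $p$-point, \eqref{mult} shows that $v$ acts on the cotangent space with rank at most one. Then $v$ vanishes along a curve, which is excluded.

So $c=0$ and $\omega$ is closed. Its image under the Cartier operator is a nonzero constant multiple of $\omega$, so a constant multiple of $\omega$ is logarithmic. On an abelian surface $\omega$ has no zeros, so $Y_0$ is K3. By Lemma \ref{RDP} (3) it has three points $A_6$, at which $v\ne0$. Our point is therefore smooth or of type $A_1$, $A_2$ or $A_3$, and \eqref{mult} gives $\len\mathcal Q\ge4$. But Lemma \ref{RDP} (1) gives $\len\mathcal Q\le4-(18+3-20)=3$.
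\end{proof}

\begin{proof}[Proof of Theorem \ref{main}: the case of one pole]
By Lemma \ref{local},
$$lN=lpK_S-L+\Delta,\qquad\Delta=\sum_E(\ord_E\omega+l\nu_E)E\ge0.$$

Step 1: Let $\alpha$ be as in Proposition \ref{vertex}, with contraction $Y$, and assume $N\cdot\alpha\le0$. We claim that all minimal valuations over curves of $Y$ are good, and that $N\cdot\alpha=0$.

On $Y$ the divisor $L-\Delta$ is nef. If a minimal valuation over $C$ is not good, then $\Delta\ge7C$. By Proposition \ref{vertex} we get $\Delta=7C$, so $l=2$. Moreover $\F$ has type II, case (b), with $C$ over $E_0$. By \eqref{int}, $\wt v$ is an affine connection, so we can take $u$ invariant. Over $U\cong\mathbb A^2$ the minimal valuations are good and the leading coefficient is a unit. After scaling and centering, $\wt\delta(u)$ is a monic cubic in $R[u]$, against Lemma \ref{weight}.

So all these valuations are good, and $M=-N$ on $Y$. Proposition \ref{notample} gives $N\cdot\alpha=0$.

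Step 2: The divisor $lN-\frac12K_S$ is pseudo-effective. Otherwise it is negative on an extremal nef class $\alpha$. Since $lp\ge14$, this class satisfies $L\cdot\alpha>13K_S\cdot\alpha$. Then $K_S\cdot\alpha=0$ and $N\cdot\alpha<0$, against Step 1.

As $N$ is not big, the positive part of its Zariski decomposition is orthogonal to $N$, hence to $K_S$. So it is pulled back from $Z$ and is semi-ample, and therefore trivial because $\kappa(N)\le0$. Thus $N\sim_\Q D$, where $D\ge K_S/2l$ has negative definite support. This gives $Y_0$ and $\W_0$, and $L\sim_\Q\Delta$ on $Y_0$.

If $C$ is a component of $\Delta$ on $Y_0$, apply Step 1 to an extremal nef class of $Y_0$ which is positive on $C$. We see that all members of $\W_0$ are good. The divisor $M=-N$ on $Y_0$ is torsion, with coefficients in $\Z[1/p]$. After a cyclic cover of degree prime to $p$, we may assume $p^nM\sim0$.

Step 3: If $\Delta=0$ on $Y_0$, then $(*)$ is Proposition \ref{torsion}. Otherwise $Y_0$ is not abelian, and Proposition \ref{vertex} gives a contraction $Y_0\to Y$ to which Proposition \ref{flat} applies. For the coordinate $u$ found there, $M$ vanishes on $Y$. Being torsion, it vanishes on $Y_0$. In case (d) the form $dx/y$ has order at most one along every curve of the resolution. By \eqref{good} its order along each curve of $Y_0$ is $0$ or $1$.

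Suppose that some $w\in\W_0$ has a center $u_0$ with a pole of order $s\ge1$. The forms $P(u_0)dx/y-du_0$ and $P'(u_0)dx/y$ are regular. The first condition gives $ds-1\le s+1$, so $d=3$ and $s=1$, and then the second fails. So $w(u)\ge0$ for all $w\in\W_0$, and $(*)$ holds with $h=u$.
\end{proof}

\section{The case $p=5$}\label{s:five}

\begin{proof}[Proof of Theorem \ref{example}]
Give $x,y,z,u$ the degrees $1,4,7,1$, and consider the derivations of degree $3$
$$\pa=y\pa_x+z\pa_y+x^{10}\pa_z,\qquad\wt\pa=\pa+u^4\pa_u.$$
We have $\pa^3x=x^{10}$ and $\wt\pa^3u=28u^{10}$, so $\pa^5=0$ and $\wt\pa^5=0$. They define $p$-closed foliations on $W=\PP(1,4,7)$ and $W'=\PP(1,4,7,1)$. Neither is proportional to the Euler field along a divisor, so both have canonical sheaf $\O(3)$. Let $Z_0$ and $X_0$ be the quotients. Their canonical divisors pull back to
$$\O_W(-12+4\cdot3)=\O_W\quad\text{and}\quad\O_{W'}(-13+4\cdot3)=\O_{W'}(-1).$$
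So every resolution of $X_0$ has Kodaira dimension $-\infty$.

We check that $Z_0$ has only rational double points. On the orbifold charts the foliation is nonsingular along $x=0$. At $(0:1:0)$ the group $\mu_4$ acts on $(x,z)$ with weights $(1,3)$, and $\pa x$ is a unit. The quotient chart has weights $(5,3)$, giving $A_3$. At $(0:0:1)$ the group $\mu_7$ acts on $(x,y)$ with weights $(1,4)$, and $\pa y$ is a unit. The quotient chart has weights $(1,20)$, giving $A_6$. On the chart $x=1$ the foliation is generated by
$$(z-4y^2)\pa_y+(1-7yz)\pa_z.$$
This field has three zeros, given by $z=4y^2$ and $28y^3=1$. At each of them the linear part has trace $-15y=0$ and determinant $84y^2\ne0$. So the quotient is a $\mu_5$-quotient with weights $(1,-1)$, of type $A_4$. Hence the minimal resolution $Z$ of $Z_0$ has $\kappa(Z)=0$.

The projection $W'\dashrightarrow W$ induces $X_0\dashrightarrow Z$. Take a resolution $X$ of $X_0$ on which this map is a morphism $f$. By Cartier descent,
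$$k(X)\otimes_{k(Z)}k(W)=k(W')=k(W)(u/x).$$
So $f$ is a separable fibration, and the normalization of $X_\eta\otimes k(W)$ is $\PP^1$. On this line $\wt\pa$ has one pole, of order $2$, at $u=\infty$. Therefore $\deg K_{X_\eta}=-2+4\cdot2=6$, and $\kappa(X_\eta)=1$.
\end{proof}

\begin{thebibliography}{CEKZ21} \small

\bibitem[ABL22]{ABL22} E. Arvidsson, F. Bernasconi, J. Lacini: {\it On the Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive characteristic}, Compositio Math. \textbf{158} (2022), 750--763.

\bibitem[BCZ18]{BCZ18} C. Birkar, Y. Chen, L. Zhang: {\it Iitaka's $C_{n,m}$ conjecture for 3-folds over finite fields}, Nagoya Math. J. \textbf{229} (2018), 21--51.

\bibitem[CEKZ21]{CEKZ21} P. Cascini, S. Ejiri, J. Koll\'ar, L. Zhang: {\it Subadditivity of Kodaira dimension does not hold in positive characteristic}, Comment. Math. Helv. \textbf{96} (2021), 465--481.

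\bibitem[CZ15]{CZ15} Y. Chen, L. Zhang: {\it The subadditivity of the Kodaira dimension for fibrations of relative dimension one in positive characteristics}, Math. Res. Lett. \textbf{22} (2015), 675--696.

\bibitem[CP09]{CP09} V. Cossart, O. Piltant: {\it Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra \textbf{320} (2008), 1051--1082; \textbf{321} (2009), 1836--1976.

\bibitem[Eji17]{Eji17} S. Ejiri: {\it Weak positivity theorem and Frobenius stable canonical rings of geometric generic fibers}, J. Algebraic Geom. \textbf{26} (2017), 691--734.

\bibitem[Eji19]{Eji19} S. Ejiri: {\it Direct images of pluricanonical bundles and Frobenius stable canonical rings of fibers}, arXiv:1909.07000.

\bibitem[EZ18]{EZ18} S. Ejiri, L. Zhang: {\it Iitaka's $C_{n,m}$ conjecture for 3-folds in positive characteristic}, Math. Res. Lett. \textbf{25} (2018), 783--802.

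\bibitem[Eke87]{Eke87} T. Ekedahl: {\it Foliations and inseparable morphisms}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. \textbf{46}, Part 2 (1987), 139--149.

\bibitem[Kaw22]{Kaw22} T. Kawakami: {\it Bogomolov--Sommese vanishing and liftability for surface pairs in positive characteristic}, Adv. Math. \textbf{409} (2022); arXiv:2108.03768.

\bibitem[Kol96]{Kol96} J. Koll\'ar: {\it Rational curves on algebraic varieties}, Springer-Verlag, Berlin (1996).

\bibitem[Lan15]{Lan15} A. Langer: {\it Generic positivity and foliations in positive characteristic}, Adv. Math. \textbf{277} (2015), 1--23.

\bibitem[LS14]{LS14} C. Liedtke, M. Satriano: {\it On the birational nature of lifting}, Adv. Math. \textbf{254} (2014), 118--137.

\bibitem[Mat17]{Mat17} Y. Matsumoto: {\it On $\mu_n$-actions on K3 surfaces in positive characteristic}, arXiv:1710.07158.

\bibitem[Mat18]{Mat18} Y. Matsumoto: {\it $\mu_p$- and $\alpha_p$-actions on K3 surfaces in characteristic $p$}, arXiv:1812.03466.

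\bibitem[Ope26]{Ope26} OpenAI: {\it Projective Hodge lines and ordinary Iitaka subadditivity}, preprint (2026), github.com/openai/math.

\bibitem[RS76]{RS76} A. N. Rudakov, I. R. Shafarevich: {\it Inseparable morphisms of algebraic surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976), 1269--1307.

\bibitem[SD74]{SD74} B. Saint-Donat: {\it Projective models of K-3 surfaces}, Amer. J. Math. \textbf{96} (1974), 602--639.

\bibitem[SB92]{SB92} N. I. Shepherd-Barron: {\it Miyaoka's theorems on the generic seminegativity of $T_X$ and on the Kodaira dimension of minimal regular threefolds}, Ast\'erisque \textbf{211} (1992), 103--114.

\bibitem[Shi74]{Shi74} T. Shioda: {\it An example of unirational surfaces in characteristic $p$}, Math. Ann. \textbf{211} (1974), 233--236.

\bibitem[Tan18]{Tan18} H. Tanaka: {\it Minimal model program for excellent surfaces}, Ann. Inst. Fourier \textbf{68} (2018), 345--376.

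\bibitem[Tan20]{Tan20} H. Tanaka: {\it Abundance theorem for surfaces over imperfect fields}, Math. Z. \textbf{295} (2020), 595--622.

\bibitem[Wah75]{Wah75} J. Wahl: {\it Vanishing theorems for resolutions of surface singularities}, Invent. Math. \textbf{31} (1975), 17--41.

\bibitem[Xu22]{Xu22} Z. Xu: {\it Note on the 3-dimensional log canonical abundance in characteristic $>3$}, arXiv:2212.04039.

\bibitem[Zha19]{Zha19} L. Zhang: {\it Subadditivity of Kodaira dimensions for fibrations of three-folds in positive characteristics}, Adv. Math. \textbf{354} (2019); arXiv:1601.06907.

\bibitem[Zha20]{Zha20} L. Zhang: {\it Abundance for 3-folds with non-trivial Albanese maps in positive characteristic}, J. Eur. Math. Soc. \textbf{22} (2020), 2777--2820.

\end{thebibliography}
\end{document}
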